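# Expansive plane continua have at least four complementary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kato asked whether a plane continuum with one, two or three complementary domains can admit an expansive homeomorphism. We prove that it cannot. In particular, no nondegenerate nonseparating plane continuum admits one. The Plykin attractor shows that the bound is sharp. The main geometric tool is the Schönflies condition of Loridant, Luo and Yang.

## 1. Introduction

A homeomorphism $h$ of a compact set $X\subset\mathbb R^2$ is *expansive* if there is $c>0$ such that $|h^nx-h^ny|\le c$ for all $n\in\mathbb Z$ implies $x=y$. We do not assume that $h$ extends to a homeomorphism of the plane. A *complementary domain* of $X$ is a component of $\mathbb R^2\setminus X$.

The Plykin attractor is a plane continuum with four complementary domains that admits an expansive homeomorphism [Pl]. Kato [K3] recorded the following problem.

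> For each $1\le n\le 3$, does there exist a plane continuum that admits an expansive homeomorphism and separates the plane into $n$ components?

**Previous results.** Expansive homeomorphisms do not exist on the closed disc (Jakobsen–Utz [JU]), on locally connected plane continua (Kato [K1]), or on chainable or decomposable circle-like continua (Kato [K2, K3]).

The strongest general results are due to Mouron. He excluded tree-like continua [M1], which settles $n=1$ in dimension one, and he settled $n=2$ in dimension one [M3]. He also constructed a two-dimensional plane continuum with an expansive homeomorphism [M2], so the restriction on dimension is a real one. Barge and Martensen [BM] classified transitive expansive attractors of surface homeomorphisms, a setting in which the map extends to the surface.

To my knowledge, $n=1$ and $n=2$ were open for continua with interior, and $n=3$ was open even in dimension one. We settle all the cases, without assuming connectedness.

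**Theorem.** *Let $X\subset\mathbb R^2$ be compact with at most three complementary domains. If $X$ admits an expansive homeomorphism, then $X$ is totally disconnected.*

**Method.** Loridant, Luo and Yang study a plane compactum through infinite families of components crossing a strip or annulus, and through the limit continua of such families. We use their criterion in the following form.

**Schönflies criterion** [LLY, Theorem 2]. *A plane continuum $K$ is locally connected if and only if, for every closed strip $S$ between two parallel lines, only finitely many components of $S\setminus K$ meet both lines.*

Suppose that unstable continua make arbitrarily tight null-homotopic returns. From these returns we extract a limit domain inside $X$. If infinitely many pieces of this domain crossed a strip, their limit would locally be unstable, and stable continua would give a contradiction. The criterion therefore makes the boundary of the domain a path. This reduces the question to a closed disc, where an upper semicontinuous decomposition into unstable continua rules out the return (Sections 4 and 5). Section 6 shows that, with at most three complementary domains, such returns cannot be avoided.

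The construction of stable and unstable continua goes back to Mañé [Ma]. Lemmas 3 and 5, and the idea of playing the two families against each other, are adapted from the work of Hiraide [H] and Lewowicz [L] on closed surfaces. Using folds of long unstable continua to contradict expansivity is Mouron's idea [M1]. All the versions needed here are proved below.

**Classical tools.** We use the following facts.

* By invariance of domain, $h$ preserves $\partial X$. If $E\subset X$ is open in the plane, then $hE$ is open and $\partial(hE)=h(\partial E)$.
* Whether a compact set separates the plane depends only on its homeomorphism type. If it separates, so does one of its components.
* The boundary bumping and cut wire theorems [N, Chapter V].
* If $\Delta$ is a bounded simply connected domain with locally connected complement, a Riemann map $\mathbb D\to\Delta$ extends continuously to $\overline{\mathbb D}$. Cross-cuts pull back to cross-cuts [Po, Chapter 2].
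* A simply connected surface is unicoherent: two closed connected sets that cover it have connected intersection.

Limits of closed sets are Kuratowski limits. On a surface, this convergence makes the closed subsets a compact metrizable space.

## 2. Setting up

Assume that $(X,h)$ is a counterexample to the theorem.

### 2.1 A reduction

**Lemma 1.** *We may assume that every component of $\operatorname{int}X$ is simply connected, and that $X$ or $\mathbb R^2\setminus X$ is connected.*

*Proof.* If $\mathbb R^2\setminus X$ is connected, both statements hold. Otherwise some component of $X$ separates the plane.

Let $Y$ be a finite union of components of $X$. No complementary domain of $Y$ lies in $X$, since its closure would enlarge one of those components. So each contains a complementary domain of $X$, and $Y$ has at most three complementary domains. A union of $k$ disjoint separating continua has at least $k+1$. Hence $X$ has only finitely many separating components, and $h$ permutes them. Powers of $h$ are expansive, so we may replace $X$ by one of these components.

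Each complementary domain of $X$ now has a nondegenerate connected boundary. Thus $\partial X$ has at most three components. Let $B$ be one of them, and pass to a power with $hB=B$. Let $X'$ be the union of $B$ and those complementary domains of $B$ that lie in $X$.

By invariance of domain, $X'$ is an invariant continuum. Each of its complementary domains contains one of $X$, so there are at most three. Since $\partial X'=B$, the components of $\operatorname{int}X'$ are bounded complementary domains of the continuum $B$. They are therefore simply connected. Replace $X$ by $X'$. ∎

If $\mathbb R^2\setminus X$ is connected, let $P$ be a closed round disc with $X$ in its interior.

Otherwise take a Riemann map onto each component of $S^2\setminus X$, centred at $\infty$ for the unbounded one. Let $P$ be the complement in $S^2$ of the images of $\{|\zeta|<1/2\}$. Then $P$ is an annulus or a pair of pants. Using radii close to $1$ gives arbitrarily small neighbourhoods $P'$ of $X$ for which $P'\hookrightarrow P$ is a homotopy equivalence. Extend $h$ to a continuous map $H:\mathbb R^2\to\mathbb R^2$, and fix such a $P'$ with $H(P')\subset P$.

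In all cases, every point of $P\setminus X$ is joined to $\partial P$ by a path in $P\setminus X$.

Put $\rho=\operatorname{dist}(X,\partial P)$ and fix an expansivity constant $c<\rho/100$. If $P$ is not a disc, take $c$ so small that every segment of length at most $c$ with ends in $X$ lies in $P'$ and has $H$-image of diameter less than $\rho$.

### 2.2 The local unstable relation

By compactness, for each $\theta>0$ there is $N(\theta)$ such that
$$|h^jx-h^jy|\le c\ \text{ for all } |j|\le N(\theta)\quad\Longrightarrow\quad |x-y|<\theta .$$
Choose $0<\delta_0<c/2$ so that $|x-y|\le\delta_0$ implies $|h^jx-h^jy|<c/2$ for $|j|\le N(c/2)$. Put $\delta=\delta_0/4$.

Define
$$D(x,y)=\sup_{n\ge0}|h^{-n}x-h^{-n}y|,\qquad D^+(x,y)=\sup_{n\ge0}|h^{n}x-h^{n}y|.$$
Call $x,y$ *related*, and write $x\sim y$, if $D(x,y)\le c$. This relation is closed and symmetric. A *chain* is a finite sequence whose consecutive points are related. Let
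$$W_m=\{(x,y):h^{-m}x\sim h^{-m}y\}.$$
These closed sets increase with $m$. The choices above give the following facts.

* **(E1)** If $|h^jx-h^jy|\le c$ for $0\le j\le n$, and this distance is at most $\delta_0$ for $j=0$ and $j=n$, then it is less than $c/2$ for all $0\le j\le n$.
* **(E2)** If $x\sim y$ and $n\ge N(\theta)$, then $D(h^{-n}x,h^{-n}y)\le\theta$.
* **(E3)** If $x\sim y$ and $|x-y|\le\delta_0$, then $D(x,y)\le c/2$. Hence $\sim$ is an equivalence relation on every set of diameter at most $\delta_0$.
* **(E4)** $D$ is continuous on each $W_m$, since by (E2) it is a uniform limit there of finite maxima. The ends of a sequence of $k$ steps, each in $W_m$, form a pair in $W_{m+N(c/k)}$.
* **(E5)** If $x\ne y$, then $h^nx\not\sim h^ny$ for all large $n$.

A continuum $A\subset X$, possibly a point, is *unstable* if $A\times A\subset W_m$ for some $m$. Subcontinua, iterates and connected finite unions of unstable continua are unstable. By (E4), sufficiently close points of a given unstable continuum are related.

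If $A$ is unstable and $\operatorname{diam}A\le\delta_0$, then all its points are related. Indeed, $D$ is continuous on $A\times A$, vanishes on the diagonal, and omits $(c/2,c]$.

After replacing $h$ by $h^{-1}$ at the outset if necessary, **there is a nondegenerate unstable continuum**. We recall Mañé's argument. If some nondegenerate continuum has all forward iterates of diameter at most $c$, use $h^{-1}$. Otherwise take nondegenerate continua $A_k$ with diameters tending to $0$. After shrinking them, there are $n_k\to\infty$ such that $\operatorname{diam}h^jA_k\le c$ for $0\le j\le n_k$, with equality at $j=n_k$. A subsequential limit of $h^{n_k}A_k$ is unstable and has diameter $c$.

### 2.3 The universal cover

Let $\Pi:\tilde P\to P$ be the universal cover, with path metric $d$ and deck group $\Gamma$. Put $\tilde X=\Pi^{-1}X$. Discs of radius $\rho$ about points of $\tilde X$ are Euclidean, and we use segments and convex polygons in them freely.

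For $x,y\in\tilde X$, write $x\sim y$ if $d(x,y)\le c$ and $\Pi x\sim\Pi y$. This relation is again closed, and transitive on sets of diameter at most $\delta_0$.

**Lemma 2.** *The polygon through a closed chain in $X$ is null-homotopic in $P$. Consequently no chain in $\tilde X$ joins $x$ to $gx$ with $g\in\Gamma\setminus\{1\}$.*

*Proof.* We may assume that $P$ is not a disc. Let $\omega_n\subset P'$ be the polygon through the $h^{-n}$-images of the chain. By (E2), $\omega_n$ is null-homotopic for large $n$. If $\omega_{n+1}$ is null-homotopic in $P$, it is so in $P'$, and hence $H(\omega_{n+1})$ is null-homotopic in $P$. By the choice of $c$, this loop is homotopic to $\omega_n$ in $P$. Descend to $n=0$. ∎

Every loop in a small enough neighbourhood of an unstable continuum $A$ is homotopic in $P$ to the polygon through a closed chain. So $A$ lifts homeomorphically to $\tilde P$. We call its lifts *lifted unstable continua*.

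## 3. Interior points

The lemmas of this section also hold for $h^{-1}$.

**Lemma 3.** *No nonempty open subset of the plane consists of mutually related points of $X$.*

*Proof.* Suppose $E$ is such a set, and let $w\in E$. For large $n$, (E2) shows that the compact set $Z_n=\{y:y\sim h^nw\}$ lies in the open set $h^nE$. On $h^nE$, the function $D(\cdot,h^nw)$ is continuous by (E4). By (E3), the intersection of $Z_n$ with the closed disc of radius $\delta_0$ about $h^nw$ is therefore both open and closed in that disc. So $Z_n$ contains the disc.

By (E5), any finite subset of $E$ then has a $\delta_0$-separated iterate. This contradicts the boundedness of $X$. ∎

**Lemma 4.** *An unstable continuum does not separate the plane.*

*Proof.* Suppose $A$ does. Choose $n$ so that, for all $j\ge n$, the diameter of $h^{-j}A$ is less than $c$ and less than the diameter of each complementary domain of $X$. The set $h^{-n}A$ has a bounded complementary domain $E$. It is too small to contain a complementary domain of $X$, so $E\subset X$.

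For $j\ge0$, the bounded open set $h^{-j}E$ has boundary in $h^{-n-j}A$, so its diameter is less than $c$. This contradicts Lemma 3. ∎

**Lemma 5.** *Every $w\in\operatorname{int}X$ lies in a continuum $A\subset X$ on which $D(w,\cdot)\le c/2$, and which either meets $\partial X$ or has diameter at least $\delta_0$.*

*Proof.* There is $n_0$ such that every closed disc $\overline B(z,\delta_0)\subset X$ contains a point $z'$ with $|h^jz-h^jz'|>c/2$ for some $0\le j\le n_0$. Otherwise a limit disc would contradict Lemma 3 for $h^{-1}$.

Let $n\ge n_0$ and $z=h^{-n}w$. There is a segment in $X$ of length at most $\delta_0$ from $z$ either to $\partial X$ or to such a point $z'$. Let $y$ be its first point with
$$\max_{0\le j\le n}|h^jz-h^jy|=c/2,$$
or its endpoint if there is no such point. In the first case $|w-h^ny|>\delta_0$ by (E1). In the second case $h^ny\in\partial X$. A subsequential limit of the continua $h^n[z,y]$ has the required properties. ∎

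## 4. Unstable continua in a disc

Call a compact set $Q\subset X$ *tame* if there is one $m$ such that $A\times A\subset W_m$ for every unstable continuum $A\subset Q$.

**Lemma 6.** *Let $Q$ be tame with connected complement, and let $\sigma\subset Q$ be an arc of diameter at most $\delta_0$. If $a,b\in\sigma$ lie in an unstable continuum contained in $Q$, then $a\sim b$.*

*Proof.* Write $u\approx v$ if an unstable continuum in $Q$ contains both points. By tameness, $\approx$ is a closed equivalence relation contained in some $W_m$. Its classes are unstable continua and form an upper semicontinuous decomposition of $Q$.

*No class $M$ lies in $\operatorname{int}Q$.* Otherwise choose $n$ with $\operatorname{diam}h^{-n}M<\delta_0$ and apply Lemma 5 at a point of $h^{-n}M\subset\operatorname{int}X$. This gives an unstable continuum properly containing $M$. By boundary bumping, it has a subcontinuum in $\operatorname{int}Q$ that still properly contains $M$, which is impossible.

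Call $(a,b)\in\sigma\times\sigma$ *bad* if $a\approx b$ and $a\not\sim b$. By (E3) and (E4), the bad pairs form a compact set. Suppose it is nonempty. Choose a bad pair spanning a minimal subarc, and replace $\sigma$ by this subarc. Let $L$ be the class of $a$ and $b$. By minimality and (E3), $L$ misses $\sigma^\circ=\sigma\setminus\{a,b\}$.

By Lemma 4, $S^2\setminus L$ is homeomorphic to a plane, in which $\sigma^\circ$ is a properly embedded line. Let $O$ be the side of this line not containing $\infty$. Then $O\subset Q$, because $S^2\setminus Q$ is connected. The class of a point of $O$ cannot lie in $O$ and cannot meet $L$. So it meets $\sigma^\circ$.

By (E4), there are disjoint nondegenerate closed end arcs $\sigma_a\ni a$ and $\sigma_b\ni b$ of $\sigma$ such that every $\approx$-equivalent pair in $\sigma_a\times\sigma_b$ is bad. The union of the classes meeting $\overline{\sigma\setminus(\sigma_a\cup\sigma_b)}$ is a compact subset of $S^2\setminus L$. By the Schönflies theorem, $O\cup\sigma^\circ$ is a closed half-plane. So there is a path in $O\cup\sigma^\circ$ from $\sigma_a$ to $\sigma_b$ that avoids this compact set.

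The path is covered by two closed sets: the union of the classes meeting $\sigma_a$, and the union of those meeting $\sigma_b$. It meets both, so one of its points lies in both. The class of that point differs from $L$ and contains a bad pair in $\sigma^\circ$. This contradicts minimality. ∎

**Proposition 7.** *Every closed topological disc $Q\subset X$ is tame. In particular, Lemma 6 applies to it.*

*Proof.* Identify $Q$ with a square and divide it into grid cells $q_1,\dots,q_M$, each of diameter at most $\delta_0$ in the plane. Order them row by row. Then $Q_k=q_1\cup\dots\cup q_k$ is a disc and $Q_k\cap q_{k+1}$ is an arc. The set $Q_1$ is tame with $m=0$.

Suppose $Q_k$ is tame with constant $m$. Write $q=q_{k+1}$, and let $A\subset Q_k\cup q$ be an unstable continuum meeting $q$. We claim that all points of $A\cap q$ are related.

Otherwise, by (E3) and (E4), $A\cap q=K_1\sqcup K_2$, where the $K_i$ are nonempty compact sets and no point of $K_1$ is related to a point of $K_2$. Apply Lemma 6 to $Q_k$ and the arc $Q_k\cap q$. It shows that no component of $A\cap Q_k$ meets both $K_1$ and $K_2$. The cut wire theorem gives a partition $A\cap Q_k=A_1\sqcup A_2$ into compact sets with $K_i\cap Q_k\subset A_i$. Then $A_1\cup K_1$ and $A_2\cup K_2$ disconnect $A$. This proves the claim.

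By boundary bumping, each point of $A\setminus q$ is joined to $A\cap q$ by a continuum in $A\cap Q_k$. So any two points of $A$ are joined by three steps in $W_m$. By (E4), $Q_{k+1}$ is tame. ∎

## 5. Lifted unstable continua do not return

**Proposition 8.** *There is $\eta\in(0,\delta)$ such that any two points of any lifted unstable continuum at distance at most $\eta$ are related.*

*Proof.* Suppose that lifted unstable continua $A_k$ contain unrelated pairs at distance at most $\theta_k$, where $\theta_k\to0$. We may assume $\theta_k<\delta$.

### Step 1. Minimal polygons

Choose $0<\theta_k'\le\theta_k$ so that points of $A_k$ within $3\theta_k'$ of each other are related. Join the unrelated pair by a simple polygonal arc in the $\theta_k'$-neighbourhood of $A_k$. Arrange that it meets the segment between the pair in finitely many points.

For $z$ on the arc, let $\lambda_k(z)$ be a nearest point of $A_k$. Call $z,z'$ *matched* if $\lambda_k(z)\sim\lambda_k(z')$. Matching is transitive on sets of diameter at most $2\delta$, and points within $\theta_k'$ of each other are matched. So being matched is a locally constant property of pairs at distance at most $\delta$.

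The ends of the arc are unmatched. Hence two intersection points that are consecutive along the segment are unmatched. Keep only the subarc between them. Together with the subsegment between them, it bounds a closed polygonal disc $R_k$. The boundary $\partial R_k$ lies within $2\theta_k$ of $\tilde X$.

A *chord* is a segment in $R_k$ of length at most $\delta$ with both ends on the retained arc. The chords with unmatched ends form a nonempty compact family. Choose one, $\sigma_k=[x_k,y_k]$, for which the subarc $\gamma_k$ from $x_k$ to $y_k$ is shortest. By minimality and transitivity, $\gamma_k\cap\sigma_k=\{x_k,y_k\}$. Let $\Delta_k\subset R_k$ be the open disc bounded by $\gamma_k\cup\sigma_k$.

**(A)** *Let $G$ be a compact convex polygon of diameter at most $\delta$ that does not contain $\sigma_k$. Two points of $\gamma_k$ joined by a path in $\overline{\Delta_k}\cap G$ are matched.*

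A shortest such path bends only at vertices of $\Delta_k$, which lie on $\gamma_k$. Its straight pieces are chords spanning proper subarcs of $\gamma_k$, so their ends are matched. Transitivity gives (A).

Call the side of $\sigma_k$ along which $\Delta_k$ lies the *front*. Let $C_k$ be the open convex set of points that lie strictly on the front side of the line of $\sigma_k$ and at distance less than $\delta$ from both $x_k$ and $y_k$.

**(B)** $C_k\subset\Delta_k$.

Otherwise a segment from the midpoint $o$ of $\sigma_k$ into $C_k$ first meets $\gamma_k$ at some $w\in C_k$. Apply (A) to the triangles $x_kow$ and $y_kow$. Then $w$ is matched with both $x_k$ and $y_k$, a contradiction.

### Step 2. The limit domain

Apply deck transformations and pass to a subsequence. We may assume that $x_k\to\tilde x$, that $y_k\to\tilde y$, that the front unit normals converge, and that the closed sets $\tilde P\setminus\Delta_k$ converge to a set $Z$. The case $\tilde x=\tilde y$ is allowed.

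Define $\tilde C$ from $\tilde x,\tilde y$ and the limit normal in the same way as $C_k$. It is nonempty, and it misses $Z$ by (B). Let $\tilde\Delta$ be the component of $\tilde P\setminus Z$ containing $\tilde C$. Then:

* every compact subset of $\tilde\Delta$ lies in $\Delta_k$ for large $k$;
* $[\tilde x,\tilde y]\subset\partial\tilde\Delta\subset Z$;
* $\tilde\Delta$ is simply connected, since a Jordan curve in it lies in $\Delta_k$, together with its inside, for large $k$.

Moreover, $\tilde\Delta\subset\tilde X$. Indeed, a point $z\notin\tilde X$ is joined to $\partial\tilde P$ by a path missing $\tilde X$. For large $k$ this path misses $\partial R_k$, so $z\notin R_k$.

By Lemma 1, $\Pi$ is injective on the component of $\Pi^{-1}(\operatorname{int}X)$ containing $\tilde\Delta$. So $\Delta=\Pi\tilde\Delta$ is a bounded simply connected domain in $X$, and $\Pi(\partial\tilde\Delta)\subset\partial\Delta$. Each $w\in\Delta$ has a unique lift $\tilde w\in\tilde\Delta$. Put $x=\Pi\tilde x$ and $y=\Pi\tilde y$. Then $[x,y]\subset\partial\Delta$.

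If $x=y$, put $T=\emptyset$. Otherwise let $T$ be the open isosceles triangle on the front side with base $[x,y]$ and height $\delta/2$. Its base angles are at least $45^\circ$, and
$$\overline T\setminus[x,y]\subset\Pi\tilde C\subset\Delta .$$
Its two other sides form a cross-cut $\sigma'$ of $\Delta$ from $x$ to $y$, of diameter at most $\delta$.

**(C)** *Let $w\in\Delta\setminus T$ and $\operatorname{dist}(w,\partial\Delta)<r\le\delta$. For large $k$, a path in $\overline{\Delta_k}$ of length less than $3r$ joins $\tilde w$ to $\gamma_k$.*

Lifting a shortest segment from $w$ to $\partial\Delta$ shows that $d(\tilde w,Z)<r$. So, for large $k$, a point $v_k\in\partial\Delta_k$ nearest to $\tilde w$ is at distance less than $r$. If $v_k\in\gamma_k$, we are done. If $v_k\in\sigma_k$ is within $2r$ of an endpoint, continue along $\sigma_k$.

Suppose neither case holds for infinitely many $k$. In the limit, $w$ lies on the front normal, at height in $(0,r]$, over a point of $[x,y]$ at distance at least $2r$ from both ends. Then $w\in T$, a contradiction.

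**(D)** *Let $G$ be a closed square of diameter at most $\delta$ containing neither $x$ nor $y$. Let $V\subset(\Delta\setminus T)\cap\operatorname{int}G$ be connected. Then any two points $a,b\in\overline V\cap\partial\Delta\cap\operatorname{int}G$ are related.*

Take $r$ so small that the $4r$-discs about $a$ and $b$ lie in $G$. Choose points of $V$ at distance less than $r$ from $a$ and from $b$, and join them by a path in $\Delta\cap\operatorname{int}G$. Lift this path to $\tilde\Delta$ and extend it at both ends by (C).

For large $k$, the result lies in $\overline{\Delta_k}$ and in a lift of $G$ that misses $x_k$. By (A), its ends are matched. Their labels project to related points within $4r+\theta_k$ of $a$ and $b$. Let $k\to\infty$ and then $r\to0$. Since $\sim$ is closed, (D) follows.

### Step 3. The Schönflies condition

We show that $\mathbb R^2\setminus\Delta$ is locally connected. Suppose not. Apply the Schönflies criterion to the continuum obtained by removing $\Delta$ from a large closed round disc. At most two components of a strip lie outside that disc. So there are a closed strip $S$ and infinitely many distinct components $U_j$ of $S\cap\Delta$ meeting both boundary lines.

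Choose a line $L$ in the interior of $S$ that misses $x$ and $y$. In each $U_j$, choose a polygonal cross-cut $\alpha_j$ of $S$ that joins the two boundary lines and is transverse to $L$. It crosses $L$ an odd number of times, so it crosses some component $\tau_j=(a_j,b_j)$ of $L\cap\Delta$ an odd number of times. Thus
$$a_j,b_j\in\partial\Delta\ \text{ lie in different components of }S\setminus\alpha_j. \tag{1}$$

The intervals $\tau_j\subset U_j$ are disjoint, so we may assume that they converge to a point $z\in L$. Choose a closed square $G\subset S$ centred at $z$, of diameter at most $\delta$, missing $x$ and $y$. Let $G'$ be a smaller concentric closed square.

For large $j$, let $V_j$ be the component of $\Delta\cap\operatorname{int}G$ containing $\tau_j$. The sets $V_j\subset U_j$ are disjoint. At most one meets the convex set $T\cap\operatorname{int}G$, and we discard it. Put
$$F_j=\overline{V_j}\cap G',\qquad E_j=F_j\cap\partial\Delta .$$

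By (D), the points of $\partial V_j\cap\operatorname{int}G$ are mutually related. In particular, so are the points of $E_j$. The areas of the $V_j$ tend to $0$, so the distance from points of $F_j$ to $\partial V_j\cap\operatorname{int}G$ tends to $0$ uniformly. Hence
$$\text{every subsequential limit of subsets of the }F_j\text{ consists of mutually related points.} \tag{2}$$

Let $w\in\tau_j$, with $j$ large. The continuum given by Lemma 5 for $h^{-1}$ is not contained in $V_j\cap\operatorname{int}G'$. By boundary bumping, there is a continuum $M_w\subset F_j$ that contains $w$, meets $E_j\cup\partial G'$, and satisfies $D^+(w,\cdot)\le c/2$.

For large $j$, no $M_w$ meets $\partial G'$. Otherwise a limit of such continua would be nondegenerate, with $D^+\le c$ on it. By (2), also $D\le c$ on it. This contradicts expansivity.

Fix a large $j$. For every $w\in\overline{\tau_j}$ there is now a point $\pi(w)\in E_j$ with $D^+(w,\pi(w))\le c/2$. At the endpoints we take $\pi(w)=w$. The point $\pi(w)$ is unique, because two candidates would satisfy both $D^+\le c$ and $D\le c$. The graph of $\pi$ is closed, so $\pi$ is continuous.

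Thus $\pi(\overline{\tau_j})$ is a connected subset of $S\cap\partial\Delta$ containing $a_j$ and $b_j$. It misses $\alpha_j\subset\Delta$, contradicting (1).

Consequently a Riemann map $\varphi:\mathbb D\to\Delta$ extends continuously to $\overline{\mathbb D}$.

### Step 4. The points $x,y$ are distinct and related

If $x=y$, put $\mathbb D^*=\mathbb D$ and $I=\partial\mathbb D$. Otherwise $\sigma'$ pulls back to a cross-cut of $\mathbb D$, one side of which maps onto $T$. Let $\mathbb D^*$ be the other side. It is bounded by the cross-cut and a closed arc $I\subset\partial\mathbb D$ whose ends map to $x$ and $y$.

We claim that each $\zeta\in I$ has a neighbourhood in $I$ whose image consists of mutually related points. If $\varphi(\zeta)\notin\{x,y\}$, apply (D) to the image of the part of $\mathbb D$ in a small disc about $\zeta$.

Suppose that $\varphi(\zeta)=x$; the case of $y$ is the same. Take an arc $I'\subset I$ that is a neighbourhood of $\zeta$, with $\operatorname{diam}\varphi(I')\le\delta_0$ and $\varphi(I')\cap\{x,y\}=\{x\}$. On each component of $I'\setminus\varphi^{-1}(x)$, the $\sim$-class of $\varphi$ is locally constant, hence constant. Each such component has an endpoint mapped to $x$. Since $\sim$ is closed, all of $\varphi(I')$ is related to $x$. The claim follows from (E3).

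By compactness, $A=\varphi(I)$ is an unstable continuum. If $x=y$, then $A=\partial\Delta$ separates the plane, contrary to Lemma 4. So $x\ne y$.

Since $A$ is the image of a path, it contains an arc $\alpha$ from $x$ to $y$. Then $J=\alpha\cup\sigma'$ is a Jordan curve. Let $z\notin X$. The loop $\varphi(\partial\mathbb D^*)$ has winding number $0$ about $z$, because $\overline\Delta\subset X$. Every loop in $A$ also has winding number $0$ about $z$, by Lemma 4. Hence so does $J$.

The closed disc bounded by $J$ therefore lies in $X$. It contains the unstable continuum $\alpha$ and the short arc $\sigma'$. Proposition 7 and Lemma 6 give $x\sim y$. By (E3),
$$D(x,y)\le c/2. \tag{3}$$

### Step 5. The contradiction

Put $r=|x-y|/20$. Apply $\varphi$ to a cross-cut of $\mathbb D^*$ running close to $I$. This gives a path in $\Delta\setminus T$ that stays at distance less than $r$ from $\partial\Delta$. Its ends lie on $\sigma'$, at distance less than $r$ from $x$ and from $y$ respectively.

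Lift the path to $\tilde\Delta$ and divide it into finitely many pieces of diameter less than $r$. For large $k$ it lies in $\Delta_k$. By (C), each division point, including the two ends, is joined to $\gamma_k$ by a path of length less than $3r$ in $\overline{\Delta_k}$. By (B), the two ends are also joined to $x_k$ and $y_k$ by segments of length less than $r$ in $\overline{\Delta_k}$.

We obtain a sequence of points of $\gamma_k$ from $x_k$ to $y_k$, with a number of terms independent of $k$. Consecutive terms are joined in $\overline{\Delta_k}$ by paths of diameter at most $7r$. Each such path lies in a square of diameter less than $10r$, which cannot contain $\sigma_k$ for large $k$. By (A), consecutive terms are matched.

By (E4), the pairs $(\Pi\lambda_k(x_k),\Pi\lambda_k(y_k))$ lie in one fixed $W_m$ for all large $k$. They are unrelated and converge to $(x,y)$. Continuity of $D$ on $W_m$ gives $D(x,y)\ge c$, contradicting (3). ∎

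## 6. Proof of the theorem

Let $A$ be a nondegenerate unstable continuum. By (E5), $h^nA$ contains arbitrarily many pairwise unrelated points when $n$ is large. By Proposition 8, the corresponding points of a lift of $h^nA$ are $\eta$-separated. Bounded subsets of $\tilde P$ are relatively compact, so
$$\text{lifted unstable continua have arbitrarily large diameter.} \tag{4}$$

If $P$ is a disc, this is already a contradiction. **This settles the nonseparating case.** From now on, $P$ is an annulus or a pair of pants.

### 6.1 Limits of lifted continua

Let $\mathcal F$ be the family of limits of sequences of lifted unstable continua. It is $\Gamma$-invariant and closed under limits. By Proposition 8, points of $F\in\mathcal F$ at distance less than $\eta$ are related.

**Lemma 9.** *If $F\in\mathcal F$ and $g\in\Gamma\setminus\{1\}$, then $F\cap gF=\emptyset$.*

*Proof.* By Lemma 2, it suffices to join any $x,y\in F$ by a finite sequence in $F$ with steps shorter than $\eta$. Let $F'$ be the set of points reachable in this way from $x$, and suppose $y\notin F'$. Then $d(F',F\setminus F')\ge\eta$.

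Take a regular level set, at a level near $\eta/2$, of a close smooth approximation to $d(\cdot,F')$. It is a properly embedded $1$-manifold with boundary in $\partial\tilde P$, at distance at least $\eta/3$ from $F$. Fix a path $\omega$ in the interior of $\tilde P$ from $x$ to $y$, transverse to the level set. Then $\omega$ crosses some component $M$ an odd number of times.

We truncate any noncompact ends of $M$. The compact set
$$X_*=\{z\in X:\operatorname{dist}(z,\mathbb R^2\setminus X)\ge\eta/8\}$$
is covered, by Lemma 1, by finitely many disjoint closed topological discs in $\operatorname{int}X$. So the components of $\Pi^{-1}X_*$ are bounded. Each noncompact end of $M$ therefore contains points $z$, arbitrarily far out, with $\Pi z\notin X_*$.

Every such $z$ is joined to $\partial\tilde P$ by a path that misses $F$ and has uniformly bounded diameter. To see this, fix a finite $\eta/8$-dense subset of $P\setminus X$, and a path in $P\setminus X$ from each of its points to $\partial P$. Go from $\Pi z$ to one of these points along a segment of length at most $\eta/4$, stopping if $\partial P$ is reached. Continue along the fixed path, and lift.

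Replace each noncompact tail of $M$ by such a path, so far out that both the tail and the new path miss $\omega$. The result $M'$ is a loop, or a compact path with ends on $\partial\tilde P$. It misses $F$ and crosses $\omega$ an odd number of times. Since $\tilde P$ is simply connected, $x$ and $y$ lie in different components of $\tilde P\setminus M'$.

But continua converging to $F$ eventually miss $M'$ and meet both of these components. This is impossible. ∎

### 6.2 A separating set

Cut $P$ along *seams*. For an annulus, use one arc joining the two boundary circles. For a pair of pants, use three disjoint arcs, one for each pair of boundary circles, cutting $P$ into two hexagons. The lifted seams cut $\tilde P$ into compact *tiles* whose adjacency graph is a tree. Call the components of $\partial\tilde P$ *boundary lines*.

By (4), there are lifted unstable continua $A_n$, each containing two points on opposite sides of a lifted seam, whose distances from that seam tend to infinity. Translate and pass to a subsequence. We may assume that the seam is a fixed $s$, joining boundary lines $\ell_0$ and $\ell_1$, and that $A_n\to F\in\mathcal F$.

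The set $F$ separates $\ell_0$ from $\ell_1$. Otherwise some path $\beta$ joining them misses $F$, and so misses $A_n$ for large $n$. Close up $\beta\cup s$ to a loop along $\ell_0$ and $\ell_1$. This loop is null-homotopic in a fixed compact set. For large $n$, a path near $A_n$ joins two points outside that compact set, crosses $s$ an odd number of times, and misses the rest of the loop. This is impossible.

Let $O$ be the component of $\tilde P\setminus F$ containing $\ell_0$. Let $V$ be the component of $\tilde P\setminus\overline O$ containing $\ell_1$. Both $V$ and $V^c=\tilde P\setminus V$ are connected. By unicoherence, $K=\partial V$ is connected. Also $K\subset F$.

For every $g\in\Gamma$,
$$\text{one of }\ V\cap gV,\quad V\cap gV^c,\quad V^c\cap gV,\quad V^c\cap gV^c\ \text{ is empty.} \tag{5}$$
This is clear for $g=1$. For $g\ne1$, the connected set $gK$ misses $K$ by Lemma 9. So one of the connected sets $\overline V$ and $V^c$ misses $gK=\partial(gV)$. That set lies in $gV$ or in $gV^c$, which proves (5).

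Each boundary line $\ell$ lies in $V$ or in $V^c$. Give it the colour $\chi(\ell)=1$ or $0$ accordingly. By (5), the pair $(\chi,\chi\circ g^{-1})$ never takes all four possible values.

The next lemma is a combinatorial form of the classical fact that simple geodesics in a pair of pants spiral to the boundary.

**Lemma 10.** *There are boundary lines $\ell,\ell'$ and $a\in\Gamma\setminus\{1\}$ such that $a\ell=\ell$ and $\chi(a^j\ell')\ne\chi(\ell)$ for all $j\ge0$.*

*Proof.* For an annulus, take the two boundary lines and a generator of $\Gamma$.

For a pair of pants, regard boundary lines as vertices, lifted seams as edges, and tiles as triangles. The triangles at a vertex $p$ are $pv_iv_{i+1}$ for $i\in\mathbb Z$, and a generator $a$ of the stabilizer of $p$ satisfies $av_i=v_{i+2}$.

The edge $s$ has ends of different colours, and every triangle has zero or two such edges. So there is a sequence $(e_i)_{i\ge0}$ of two-coloured edges such that $e_i,e_{i+1}$ are different sides of a triangle $t_i$, with $t_i\ne t_{i+1}$. Let $p_i$ be the common vertex of $e_i$ and $e_{i+1}$. Call $i\ge1$ a *switch* if $p_{i-1}\ne p_i$.

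*Successive switches are adjacent integers.* Let $i<j$ be successive switches. Then $e_i,\dots,e_j$ are edges $pv_1,\dots,pv_m$, where $m=j-i+1$. Also $e_{i-1}=v_0v_1$ and $e_{j+1}=v_mv_{m+1}$. Say $\chi(p)=0$. Then $v_1,\dots,v_m$ have colour $1$, while $v_0$ and $v_{m+1}$ have colour $0$. If $m\ge3$, the values of $(\chi,\chi\circ a^{-1})$ at $p,v_2,v_3,v_{m+1}$ are
$$(0,0),\quad(1,0),\quad(1,1),\quad(0,1).$$
This contradicts (5). So $m=2$.

*There are no four consecutive switches.* Suppose $i,\dots,i+3$ are switches. Write
$$e_i=uv,\quad t_{i-1}=uvw,\quad t_i=uvw',\quad e_{i-1}=uw,\quad e_{i+1}=vw'.$$
Then $\chi$ splits the four vertices into $\{u,w'\}$ and $\{v,w\}$.

The vertices $w,w'$ cover the same boundary circle, so $e_{i-1},e_i,e_{i+1}$ cover three different seams. The same holds at each switch. Hence $e_{i+2},e_{i+3},e_{i+4}$ cover the same seams as $e_{i-1},e_i,e_{i+1}$, in this order.

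Choose $g\in\Gamma$ with $ge_{i+3}=e_i$. Adjacent tiles cover different hexagons, so $gt_{i+2}=t_i$ and $gt_{i+3}=t_{i-1}$. It follows that $ge_{i+2}=uw'$ and $ge_{i+4}=vw$. Thus $\chi\circ g^{-1}$ splits the four vertices into $\{u,w\}$ and $\{v,w'\}$. This again contradicts (5).

So there are at most three switches, and $p_i$ is eventually a constant vertex $\ell$. From then on, the $e_i$ are consecutive edges $\ell v_1,\ell v_2,\dots$. Take $\ell'=v_1$ and the generator $a$ with $av_i=v_{i+2}$. ∎

### 6.3 Conclusion

Take $\ell,\ell',a$ from Lemma 10. Let $S_0$ be whichever of $V$ and $V^c$ contains $\ell$, and put $S_j=a^{-j}S_0$ for $j\ge0$. Every $S_j$ contains $\ell$ and misses $\ell'$. By (5), either $S_0\subset S_1$ or $S_1\subset S_0$. Applying powers of $a^{-1}$ shows that the sequence $(S_j)$ is monotone.

Fix a path $\omega:[0,1]\to\tilde P$ from $\ell$ to $\ell'$, and set
$$r_j=\sup\{t:\omega([0,t])\subset S_j\},\qquad z_j=\omega(r_j).$$
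The sequence $(r_j)$ is monotone, so $z_j$ converges to a point $z$. Also $z_j\in\partial S_j=a^{-j}K\subset a^{-j}F$.

Therefore $a^{-j}F$ contains both $z_j$ and $az_{j+1}$. A subsequential limit of the sets $a^{-j}F$ belongs to $\mathcal F$ and contains both $z$ and $az$. Since $a\ne1$, this contradicts Lemma 9. The theorem is proved. ∎
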